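\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\tH}{\tilde{\mathrm{H}}}
\newcommand{\tq}{\tilde{q}}
\newcommand{\ci}{\mathrm{c}}
\newcommand{\tdd}{\mathrm{td}^{1/2}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Kn}{\mathrm{K3}^{[n]}}

\title{An effective bound for extremal rays of hyper-K\"ahler manifolds}
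\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit lower bound for the Beauville--Bogomolov--Fujiki square of the primitive curve classes which cut out the K\"ahler cone of a compact hyper-K\"ahler manifold. It holds for every deformation type and involves only the dimension, the Fujiki constant and one elementary divisor of the second cohomology lattice. This makes the boundedness theorem of Amerik and Verbitsky effective and removes its hypothesis on the second Betti number. For lines in Lagrangian planes we prove a second bound, which is attained in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{K3 surfaces and extremal rays}
Every wall of the K\"ahler cone of a K3 surface is orthogonal to a curve of self-intersection $-2$. This one number turns the description of the cone into a problem about lattices.

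Let $X$ be a compact irreducible hyper-K\"ahler manifold of dimension $2n\geq 4$. Its Beauville--Bogomolov--Fujiki (BBF) form $q$ is a primitive integral bilinear form on $\h^2(X,\BZ)$ of signature $(3,b_2(X)-3)$, and
\[
\int_X x^{2n}=c_X\, q(x)^n
\]
for a positive rational number $c_X$, the Fujiki constant. We use $q$ to regard curve classes as elements of the dual lattice $\h^2(X,\BZ)^\vee\subset \h^2(X,\BQ)$. Hassett and Tschinkel \cite{HT} proposed that the primitive generator $R$ of an extremal ray satisfies $q(R)\geq -C$ for a constant $C$ attached to the deformation type of $X$, and that lines in Lagrangian projective spaces are the extreme case.

\subsection{Wall classes}
The following notion covers extremal rays of negative square and also makes sense when $X$ is not projective.

\begin{defn}
A primitive class $R\in \h^2(X,\BZ)^\vee$ of type $(1,1)$ with $q(R)<0$ is a \textit{wall class} if some parallel transport Hodge isometry $\h^2(X,\BZ)\cong \h^2(X',\BZ)$ takes $R^\perp$ to a hyperplane supporting a codimension one face of the K\"ahler cone of a hyper-K\"ahler manifold $X'$.
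\end{defn}

Up to scaling, these are the MBM classes of \cite{AVcurves} and the wall divisors of \cite{Mongardi}. Amerik and Verbitsky \cite{AVcone,AVorbits} proved that their squares are bounded if $b_2(X)\geq 5$, and deduced the Kawamata--Morrison cone conjecture. Their proof goes by contradiction, through Ratner's theory of unipotent flows, and does not produce a bound. This leaves the problem of finding one for an arbitrary hyper-K\"ahler manifold.

\subsection{An explicit bound}
Let $d_1\mid d_2\mid d_3\mid\cdots$ be the elementary divisors of a Gram matrix of $q$ and put $d_X=d_3$. This integer divides the discriminant of $q$, and it equals $1$ for all known deformation types. Our main result solves the above problem.

\begin{thm}\label{thm:main}
Let $X$ be a hyper-K\"ahler manifold of dimension $2n\geq 4$. Every wall class $R$ on $X$ satisfies
\[
q(R)\geq -C_X,\qquad\text{where}\quad C_X=(6n^2)^4\,(2d_X)^{n-1}\,c_X .
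\]
\end{thm}

There is no assumption on $b_2(X)$. Since wall classes cut out the K\"ahler cone (Theorem~\ref{thm:AV}), we obtain a numerical criterion.

\begin{cor}
Let $\omega$ be a K\"ahler class and $x$ a class in the positive cone of $\h^{1,1}(X,\BR)$. Assume that $x\cdot R>0$ for all $R\in\h^2(X,\BZ)^\vee$ of type $(1,1)$ with $-C_X\leq q(R)<0$ and $\omega\cdot R>0$. Then $x$ is a K\"ahler class.
\end{cor}

The cone conjecture for projective $X$ is deduced from boundedness in \cite{AVcurves,MY}. Theorem~\ref{thm:main} therefore gives a proof of it which uses no homogeneous dynamics.

Here is the idea. After a deformation, $R$ is contracted by a birational morphism. Let $E$ be a component of the exceptional locus, $k$ its codimension, $B$ its image and $F$ a general fibre of $E\to B$. The class $[E]$ is primitive for every class orthogonal to $R$. Through the Looijenga--Lunts--Verbitsky (LLV) algebra this forces a Fujiki relation on $B$, whose constant is bounded from below by integrality. The Hodge--Riemann relations then bound $|q(R)|^k$ in terms of $|E\cdot F|/(\deg F)^2$. Finally, this quotient is bounded in terms of $n$ alone, however singular $F$ may be.

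\subsection{Lagrangian planes}
By a \textit{Lagrangian plane} we mean a submanifold $P\cong\BP^n$ of $X$. For these we can do much better. Define $r_X>0$ by
\begin{equation}\label{eq:r}
\int_X \ci_2(X)\,x^{2n-2}=\frac{24\,r_X\,c_X}{2n-1}\,q(x)^{n-1}.
\end{equation}

\begin{thm}\label{thm:plane}
Let $\ell$ be the class of a line in a Lagrangian plane $P\subset X$. Then
\[
q(\ell)\geq-\frac{(n+3)^2}{8r_X}.
\]
If equality holds, then every line bundle $L$ on $X$ satisfies
\[
\chi(X,L)=\binom{\frac{n+3}{8r_X}\,q(L)+n+1}{n}.
\]
\end{thm}

The Hilbert scheme $S^{[n]}$ of a K3 surface has $r_X=(n+3)/4$, and a smooth rational curve on $S$ gives a Lagrangian plane with $q(\ell)=-(n+3)/2$. So the inequality is sharp in every dimension. It can be an equality only if, after rescaling $q$, the Riemann--Roch polynomial of $X$ is that of $S^{[n]}$.

We should say what is not proved. The constant $C_X$ is far from optimal in the known examples. Nor do we show that, for an arbitrary deformation type, the least square of a wall class is attained by lines in Lagrangian planes. That part of the proposal in \cite{HT} is not settled here.

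\subsection{Organization of the paper}
Section~\ref{sec:recollections} collects what we need about the LLV algebra and reduces Theorem~\ref{thm:main} to projective contractions. The cohomology class of an exceptional locus is studied in Section~\ref{sec:loci}. In Section~\ref{sec:fibres} we estimate $E\cdot F$ and prove Theorem~\ref{thm:main}. Theorem~\ref{thm:plane} is proved in Section~\ref{sec:planes}, which relies only on Section~\ref{subsec:LLV}.

\subsection{Relation to other work}
As far as we know, explicit bounds were available in two situations. Prime exceptional divisors are treated for all deformation types by Markman \cite{MarkmanPrime}, who uses that the associated reflections are integral. For the four known deformation types the wall classes have been classified by means of moduli spaces of sheaves \cite{BHT,Mongardi,Yoshioka,MR,MO}.

Constraining $q(\ell)$ by comparing the self-intersection of a Lagrangian plane with the Fujiki relations is a method of Hassett--Tschinkel, developed in \cite{HHT,BJ}. For $\Kn$-type, the equality $q(\ell)=-(n+3)/2$ is due to Bakker \cite{Bakker} and Oberdieck \cite{Oberdieck}. The LLV algebra was applied to the class of a plane in \cite{Song,Oberdieck}. The use of the Hodge--Riemann relations for exceptional loci of semismall maps goes back to de Cataldo--Migliorini \cite{dCM}. The proof of Theorem~\ref{thm:plane} rests on the fact that $\CO_X$ and $\CO_P$ are atomic in the sense of Beckmann \cite{Beckmann}, see also \cite{MarkmanObs}.

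\subsection*{Conventions}
All varieties are complex. We write $q(x)=q(x,x)$, and $x\cdot R=q(x,R)$ if $R$ is a curve class. Line bundles are identified with their first Chern classes.

\section{Recollections}\label{sec:recollections}

\subsection{The LLV algebra}\label{subsec:LLV}
The results recalled here are due to Looijenga--Lunts \cite{LL} and Verbitsky \cite{Verbitsky}.

Let $h$ act on $\h^j(X,\BR)$ as multiplication by $j-2n$, and let $e_x$ be cup product with $x\in\h^2(X,\BR)$. If $q(x)=0$, then $x^{n+1}=0$. If $q(x)\neq0$, there is an $\mathfrak{sl}_2$-triple $(e_x,h,\Lambda_x)$. These triples generate the LLV algebra. It is isomorphic to $\so(\tH)$, where
\[
\tH=\BR\alpha\oplus\h^2(X,\BR)\oplus\BR\beta
\]
carries the extension $\tq$ of $q$ for which $\alpha,\beta$ are isotropic and orthogonal to $\h^2(X,\BR)$, with $\tq(\alpha,\beta)=-1$. For $y\in\h^2(X,\BR)$ the action on $\tH$ is
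\begin{align*}
e_x\alpha&=x, & e_xy&=q(x,y)\beta, & e_x\beta&=0,\\
\Lambda_x\alpha&=0, & q(x)\Lambda_xy&=2q(x,y)\alpha, & q(x)\Lambda_x\beta&=2x.
\end{align*}
In particular, the operator $q(x)\Lambda_x$ depends linearly on $x$. The subalgebra $\so(\h^2(X,\BR))$ acts on $\h^\ast(X,\BR)$ by derivations, kills the top degree, and contains the operator which is $\sqrt{-1}\,(p-p')$ on $\h^{p,p'}(X)$.

\begin{lem}\label{lem:HR}
Let $a\in\h^{1,1}(X,\BR)$ with $q(a)>0$ and let $0\leq k\leq n$. The form
\[
(u,v)\mapsto(-1)^k\int_X u\,v\,a^{2n-2k}
\]
is positive definite on the space of $u\in\h^{k,k}(X,\BR)$ with $a^{2n-2k+1}u=0$.
\end{lem}

\begin{proof}
The connected group generated by $\so(\h^{1,1}(X,\BR))$ acts by ring automorphisms which preserve the Hodge decomposition and the integral. It moves $a$ or $-a$ to a K\"ahler class, and for a K\"ahler class the statement is the Hodge--Riemann bilinear relation.
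\end{proof}

\subsection{Walls and contractions}
We use two results on the birational geometry of $X$. For the first, see \cite[Secs.~5--6]{AVcurves} and \cite{Mongardi}. For the second, see \cite{Wierzba} and also \cite[Sec.~4]{AVcurves}.

\begin{thm}[Amerik--Verbitsky, Mongardi]\label{thm:AV}
A parallel transport of a wall class is again a wall class, provided it is of type $(1,1)$. The K\"ahler cone is a connected component of the complement, in the positive cone, of the hyperplanes orthogonal to wall classes.
\end{thm}

\begin{thm}[Wierzba]\label{thm:W}
Let $\pi\colon X\to\bar X$ be a birational morphism from a projective hyper-K\"ahler manifold onto a normal projective variety. If $E$ is an irreducible component of the exceptional locus, of codimension $k$, then $\dim\pi(E)=2n-2k$.
\end{thm}

The point of the next reduction is that the ample line bundle has degree exactly one on $R$.

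\begin{prop}\label{prop:reduction}
Let $R$ be a wall class. After replacing $X$ by a deformation and $R$ by a parallel transport of $\pm R$, the following hold.
\begin{enumerate}
\item[(i)] $X$ is projective, and there is a birational morphism $\pi\colon X\to\bar X$ onto a normal projective variety which is not an isomorphism.
\item[(ii)] The class of every curve contracted by $\pi$ is a positive multiple of $R$.
\item[(iii)] There is an ample line bundle $L$ with $L\cdot R=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $q(R)<0$, we have $b_2(X)\geq4$. As $R$ is primitive, there is $\lambda\in\h^2(X,\BZ)$ with $\lambda\cdot R=1$. Adding a large multiple of an integral class of positive square in $R^\perp$, we arrange that $q(\lambda)>0$. The plane $N=\BQ R\oplus\BQ\lambda$ has signature $(1,1)$, so $N^\perp$ has signature $(2,b_2(X)-4)$. Choose a very general period in $N^\perp$. By the surjectivity of the period map and the projectivity criterion \cite{Huybrechts}, we may assume that $X$ is projective with $\NS(X)_\BQ=N$.

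By Theorem~\ref{thm:AV}, $R$ is still a wall class. After a parallel transport Hodge isometry, $R^\perp$ supports a face of the K\"ahler cone. Take a class of positive square on this face and project it orthogonally to $N_\BR$. This does not change its degree on any curve. Hence the line $R^\perp\cap N$ is spanned by a nef line bundle $a$. It is big, because $q(a)>0$, and it is not ample.

By the base point free theorem, a multiple of $a$ defines a morphism $\pi$ as in (i). The classes of contracted curves lie in $a^\perp\cap N=\BQ R$, which gives (ii) after possibly changing the signs of $R$ and $\lambda$. Then $\lambda$ is $\pi$-ample, and $L=\lambda+ta$ satisfies (iii) for an integer $t\gg0$.
\end{proof}

\section{Exceptional loci}\label{sec:loci}

In this section and the next, $X$, $R$, $\pi$ and $L$ are as in Proposition~\ref{prop:reduction}. Let $a$ be the pullback of a very ample line bundle on $\bar X$. Fix an irreducible component $E$ of the exceptional locus, of codimension $k$, and put
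\[
m=n-k,\qquad B=\pi(E).
\]
By Theorem~\ref{thm:W} we have $1\leq k\leq n$ and $\dim B=2m$. Let $F$ be a general fibre of $E\to B$. It is reduced of pure dimension $k$, but we do not assume that it is irreducible or smooth. Finally, set
\[
W=\{x\in\h^2(X,\BZ)\mid x\cdot R=0\}.
\]

\subsection{A Fujiki relation for the base}

\begin{lem}\label{lem:descent}
Pullback by $\pi$ identifies $\h^2(\bar X,\BZ)$ with $W$.
\end{lem}

\begin{proof}
As $K_X=0$, the variety $\bar X$ has canonical, hence rational, singularities. The exponential sequence gives $R^1\pi_\ast\BZ=0$, so the Leray spectral sequence yields an exact sequence
\[
0\to\h^2(\bar X,\BZ)\to\h^2(X,\BZ)\to\h^0(\bar X,R^2\pi_\ast\BZ).
\]
Pulled back classes lie in $W$. Conversely, we have to show that $x\in W$ vanishes on every fibre $X_y$ of $\pi$. Since the singularities are rational, $\h_2(X_y,\BQ)$ is spanned by algebraic curves \cite[Sec.~12.1]{KM}. Thus $x|_{X_y}$ is torsion. Since they are log terminal, $X_y$ is simply connected \cite{Takayama}, so that $\h^2(X_y,\BZ)$ is torsion free.
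\end{proof}

We can therefore define a polynomial on $W_\BR$, taking integer values on $W$, by
\[
\varphi(x)=\int_Bx^{2m}.
\]
Intersecting $B$ with $2m$ general hyperplanes shows that $a^{2m}[E]=\varphi(a)[F]$. The space $\h^{4m}(B,\BR)$ is one-dimensional and $\h^{4m+2}(B,\BR)=0$. It follows that
\begin{equation}\label{eq:primitive}
x^{2m}[E]=\varphi(x)[F]\quad\text{and}\quad x^{2m+1}[E]=0\qquad\text{for all }x\in W_\BR.
\end{equation}

\begin{prop}\label{prop:Fujiki}
There is a constant $c_B\geq(2d_X)^{-m}$ such that $\varphi(x)=c_B\,q(x)^m$ for all $x\in W_\BR$.
\end{prop}

\begin{proof}
Let $x\in W_\BR$ with $q(x)\neq0$. By \eqref{eq:primitive}, the class $[E]$ is a lowest weight vector of weight $-2m$ for the triple $(e_x,h,\Lambda_x)$. Hence $\Lambda_x^{2m}e_x^{2m}[E]=((2m)!)^2[E]$, that is,
\[
\varphi(x)\,\bigl(q(x)\Lambda_x\bigr)^{2m}[F]=((2m)!)^2\,q(x)^{2m}\,[E].
\]
The operator $q(x)\Lambda_x$ is linear in $x$, so this is an identity of polynomials on $W_\BR$. As $[E]\neq0$, the polynomial $\varphi$ divides $q^{2m}$. Now $q|_W$ is non-degenerate of rank $b_2(X)-1\geq3$ and hence irreducible. Comparing degrees gives $\varphi=c_Bq^m$, and $c_B>0$ because $\varphi(a)>0$.

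Let $g$ be the greatest common divisor of the integers $q(x,y)$ with $x,y\in W$. The greatest common divisor of the values $q(x)$ on $W$ divides $2g$. Since $\varphi$ is integral on $W$, the number $c_B(2g)^m$ is a positive integer. It remains to see that $g$ divides $d_X$.

We have $\h^2(X,\BZ)=W\oplus\BZ L$. For $x\in W$ the linear form $q(x,-)$ is congruent to $q(x,L)R$ modulo $g$. Therefore the image of
\[
\h^2(X,\BZ)\to\h^2(X,\BZ)^\vee\otimes\BZ/g
\]
lies in the subgroup generated by $R$ and $q(L,-)$, and so it can be generated by two elements. On the other hand, this image is the direct sum of the cyclic groups of order $g/\gcd(g,d_i)$. A prime dividing the third of these orders would divide the first three. Hence $g\mid d_3=d_X$.
\end{proof}

\subsection{The Hodge--Riemann inequality}
Consider the constant
\[
\gamma_{n,k}=\frac{4^k\binom{2m}{m}}{\binom{2n}{n}\binom{2m+k+1}{k}}.
\]
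We have $\gamma_{n,k}\leq1$, since
\[
\frac{4^k\binom{2m}{m}}{\binom{2n}{n}}=\prod_{j=m+1}^{n}\frac{2j}{2j-1}\leq\prod_{j=1}^{k}\frac{j+1}{j}=k+1\leq\binom{2m+k+1}{k}.
\]

\begin{prop}\label{prop:HR}
We have
\[
c_B\,(L^k\cdot F)^2\,|q(R)|^k\leq\gamma_{n,k}\,c_X\,|E\cdot F|.
\]
\end{prop}

\begin{proof}
Put $z=R/q(R)$. Then $q(a,z)=0$ and $q(z)=1/q(R)$. Moreover $L-z\in W_\BR$, so $z^k\cdot F=L^k\cdot F$. Let $u$ be the class given by Lemma~\ref{lem:u} below. It is of type $(k,k)$, and both $u$ and $[E]$ are killed by $a^{2m+1}$. As $u-z^k$ is divisible by $a$, we get from \eqref{eq:primitive}
\[
\int_Xu\,[E]\,a^{2m}=\varphi(a)\,(L^k\cdot F),\qquad\int_X[E]^2a^{2m}=\varphi(a)\,(E\cdot F).
\]
The Cauchy--Schwarz inequality for the definite form of Lemma~\ref{lem:HR} now reads
\[
\varphi(a)^2\,(L^k\cdot F)^2\leq\varphi(a)\,|E\cdot F|\cdot\gamma_{n,k}\,c_X\,|q(R)|^{-k}\,q(a)^m.
\]
Substituting $\varphi(a)=c_Bq(a)^m$ gives the assertion.
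\end{proof}

\begin{lem}\label{lem:u}
Let $a,z\in\h^2(X,\BR)$ be orthogonal classes with $q(a)>0>q(z)$. There is a class $u\in\BR[a,z]$ of degree $2k$ such that $u-z^k$ is divisible by $a$, $a^{2m+1}u=0$, and
\[
\int_Xu^2a^{2m}=\gamma_{n,k}\,c_X\,q(z)^k\,q(a)^m.
\]
\end{lem}

\begin{proof}
By rescaling we may assume $q(a)=1$ and $q(z)=-1$. The classes $y_\pm=a\pm z$ are isotropic, so $y_\pm^{n+1}=0$. Thus $\BR[a,z]$ is a quotient of $\h^\ast(\BP^n\times\BP^n,\BR)$, with $y_\pm$ the two hyperplane classes. The Fujiki relation gives
\[
I:=\int_Xy_+^ny_-^n=4^nc_X\binom{2n}{n}^{-1}.
\]
Set
\[
u_0=\sum_{i+j=k}(-1)^j\,\frac{(m+i)!\,(m+j)!}{i!\,j!}\,y_+^iy_-^j.
\]
The dual Lefschetz operator of $\BP^n$ sends $y^i$ to $i(n-i+1)y^{i-1}$. The sum of these operators for the two factors kills $u_0$. So $u_0$ is primitive on $\BP^n\times\BP^n$ for $y_++y_-=2a$, and therefore $a^{2m+1}u_0=0$.

Modulo $a$ we have $y_\pm\equiv\pm z$, so that $u_0\equiv sz^k\equiv sy_+^k$ with
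\[
s=(m!)^2\sum_{i+j=k}\binom{m+i}{i}\binom{m+j}{j}=(m!)^2\binom{2m+k+1}{k}.
\]
Let $u=u_0/s$. Extracting the coefficient of $y_+^ny_-^n$, we find
\begin{align*}
\int_Xu^2a^{2m}&=\frac{1}{4^ms}\int_Xu_0\,y_+^k\,(y_++y_-)^{2m}\\
&=\frac{(2m)!\,I}{4^ms}\sum_{j=0}^k(-1)^j\binom kj\binom{m+j}{k}
=(-1)^k\,\frac{(2m)!\,I}{4^ms}.
\end{align*}
The last expression equals $(-1)^k\gamma_{n,k}c_X$.
\end{proof}

\begin{example}
For the Hilbert--Chow morphism of $S^{[2]}$ we have $k=1$, $c_X=3$, $\gamma_{2,1}=1/3$, $c_B=4$, $L\cdot F=1$, $E\cdot F=-2$ and $q(R)=-1/2$. So Proposition~\ref{prop:HR} is an equality in this case.
\end{example}

\section{Self-intersection of the fibres}\label{sec:fibres}

If $F\cong\BP^k$, then $|E\cdot F|=k+1$. In general we use the following estimate, which needs no information on the geometry of $F$.

\begin{prop}\label{prop:self}
For every very ample line bundle $A$ on $X$ we have
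\[
|E\cdot F|\leq(4n)^{2k}\,(A^k\cdot F)^2.
\]
\end{prop}

\begin{proof}
\emph{Step 1.} Let $T\subset X$ be the preimage of the intersection of $2m$ general hyperplane sections of $\bar X$. By Bertini's theorem $T$ is smooth of dimension $2k$. The scheme $E\cap T$ is a disjoint union of general fibres of $E\to B$, and we may take $F$ to be one of them. Hence $E\cdot F$ is the self-intersection number of $F$ in $T$. The normal bundle of $T$ in $X$ is trivial along $F$, so $\CT_T|_F$ and $\CT_X|_F$ have the same Chern classes.

Let $Y$ be the blow-up of $F\times F$ along the diagonal. Let $Z\subset Y$ be the exceptional divisor and $\xi=-Z|_Z$. We compute the self-intersection of $F$ by intersecting $F\times F$ with the diagonal of $T\times T$. By \cite[Prop.~6.1, Cor.~4.2.2]{Fulton} this gives
\begin{equation}\label{eq:Segre}
E\cdot F=\sum_{i=0}^{2k-1}\int_Z\ci_i(X)\,\xi^{2k-1-i}.
\end{equation}

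\emph{Step 2.} Let $D$ be the pullback of $A\boxtimes A$ to $Y$ and put $M=D-Z$. The diagonal of a projective space is cut out by the equations $x_iy_j-x_jy_i$. Hence $M$ is base point free, and so is $D$. The numbers $\int_YM^jD^{2k-j}$ are non-negative, and their successive differences are the non-negative numbers $\int_ZM^jD^{2k-1-j}$. It follows that
\begin{equation}\label{eq:degrees}
0\leq\int_ZM^jD^{2k-1-j}\leq\delta,\qquad\delta:=\int_YD^{2k}=\binom{2k}{k}(A^k\cdot F)^2.
\end{equation}
On $Z$ we have $D=2A$ and $\xi=M-D$.

\emph{Step 3.} The bundle $V=\Omega_X\otimes A^{\otimes2}$ is globally generated. Since $K_X=0$, its pullback to $Z$ has first Chern class $2nD$. Schur polynomials in the Chern classes of a globally generated bundle are non-negative on effective cycles \cite[Sec.~12.1]{Fulton}. Both $\ci_j$ and $\ci_1^j-\ci_j$ are sums of Schur polynomials. So for every monomial $Q$ of degree $2k-1-j$ in $M$ and $D$,
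\[
0\leq\int_Z\ci_j(V)\,Q\leq(2n)^j\int_ZD^jQ\leq(2n)^j\delta .
\]
On $Z$ we have
\[
\ci_i(\Omega_X)=\sum_{j=0}^i\binom{2n-j}{i-j}\ci_j(V)(-D)^{i-j},\qquad\binom{2n-j}{i-j}\leq\frac{(2n)^{i-j}}{(i-j)!}.
\]
Therefore $\left|\int_Z\ci_i(X)\,Q\right|\leq3(2n)^i\delta$ for every monomial $Q$ of degree $2k-1-i$. Expand the powers of $\xi=M-D$ in \eqref{eq:Segre}. Using $n\geq2$ and $\binom{2k}{k}\leq2^{2k-1}$, we obtain
\[
|E\cdot F|\leq3\delta\sum_{i=0}^{2k-1}(2n)^i\,2^{2k-1-i}\leq6\,(2n)^{2k-1}\delta\leq(4n)^{2k}(A^k\cdot F)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The numbers $q(R)$, $c_X$ and $d_X$ are unchanged by the reduction in Proposition~\ref{prop:reduction}. Since $K_X=0$, the theorem of Angehrn--Siu \cite{AS} shows that $(2n^2+n+1)L$ is base point free. By Castelnuovo--Mumford regularity \cite[Ex.~1.8.23]{Lazarsfeld}, the line bundle $A=tL$ is then very ample for
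\[
t=(2n+2)(2n^2+n+1)\leq9n^3.
\]
Proposition~\ref{prop:self} yields
\[
|E\cdot F|\leq(4nt)^{2k}(L^k\cdot F)^2\leq(6n^2)^{4k}(L^k\cdot F)^2.
\]
Insert this into Proposition~\ref{prop:HR}. The unknown positive number $L^k\cdot F$ cancels. With $\gamma_{n,k}\leq1$ and Proposition~\ref{prop:Fujiki}, we are left with
\begin{equation}\label{eq:final}
|q(R)|\leq(6n^2)^4\,\bigl((2d_X)^{n-k}c_X\bigr)^{1/k}.
\end{equation}

To eliminate $k$, observe that the polynomial $\int_Xx^{2n-1}y=c_X\,q(x)^{n-1}q(x,y)$ in $(x,y)$ has integer coefficients with respect to an integral basis. The content of $q(x,y)$ is $1$, and that of $q(x)$ is $1$ or $2$. By Gauss's lemma, $2^{n-1}c_X$ is a positive integer. Thus $(2d_X)^{n-1}c_X\geq1$, and the right hand side of \eqref{eq:final} is at most $C_X$.
\end{proof}

\section{Lagrangian planes}\label{sec:planes}

We return to an arbitrary hyper-K\"ahler manifold $X$. For $v\in\h^{2j}(X,\BR)$ put $v^\vee=(-1)^jv$, and consider the Mukai pairing
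\[
\langle v,w\rangle=\int_Xv^\vee w
\]
on the even cohomology. It is symmetric, and the LLV algebra acts by skew-symmetric operators. For a non-isotropic vector $u\in\tH$ we write $\so(u^\perp)\subset\so(\tH)$ for its annihilator.

The square root $\tdd$ of the Todd class of $X$ satisfies $\langle\tdd,\tdd\rangle=\chi(X,\CO_X)=n+1$. We need the following form of the statement that $\CO_X$ is atomic \cite{Beckmann}, see also \cite{BeckmannExt,MarkmanObs}.

\begin{thm}[Beckmann, Markman]\label{thm:atomic}
The class $\tdd$ is annihilated by $\so\bigl((\alpha+r_X\beta)^\perp\bigr)$.
\end{thm}

The coefficient of $\beta$ agrees with \eqref{eq:r}. Indeed, the annihilator contains $q(x)\Lambda_x-2r_Xe_x$, which in degree two gives $q(x)\Lambda_x\ci_2(X)=48r_X\,x$. This implies \eqref{eq:r} by the Lefschetz decomposition.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We may assume that $q(\ell)<0$, and then $b_2(X)\geq4$. Put
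\[
u_1=\frac{\alpha+r_X\beta}{\sqrt{2r_X}},\qquad u_2=\frac{\ell}{\sqrt{-q(\ell)}},\qquad\mu=\sqrt{-2r_X\,q(\ell)}.
\]
Both vectors have square $-1$ in $\tH$. We have to prove that $\mu\leq(n+3)/2$.

\emph{Step 1.} Let $J\subset\h^\ast(X,\BR)$ be the space of classes annihilated by $\so(u_2^\perp)$. This Lie algebra contains $h$ and the operator defining the Hodge decomposition. It also contains $e_a$ for some $a\in\h^{1,1}(X,\BR)$ with $q(a)>0$. So $J$ consists of $a$-primitive classes of type $(n,n)$. By Lemma~\ref{lem:HR}, the Mukai pairing is positive definite on $J$.

If $x\cdot\ell=0$, then $x|_P=0$ and $e_x[P]=0$. As $h[P]=0$, we also have $\Lambda_x[P]=0$ whenever $q(x)\neq0$. These operators generate $\so(u_2^\perp)$, so $[P]\in J$. The normal bundle of $P$ is $\Omega_P$, whence $\langle[P],[P]\rangle=n+1$.

\emph{Step 2.} The group $G=\mathrm{Spin}(\tH\otimes\BC)$ acts algebraically on $\h^\ast(X,\BC)$. The stabilizers of $u_1$ and $u_2$ are connected. By Theorem~\ref{thm:atomic} and Step~1, they fix $\tdd$ and $[P]$ respectively. Hence $\langle g\,\tdd,[P]\rangle$ depends only on $gu_1$, and defines a regular function on the quadric $\tq=-1$ which is invariant under $\mathrm{SO}(u_2^\perp)$. Every such function is a polynomial in $\tq(-,u_2)$. Thus there is a polynomial $p$ with
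\begin{equation}\label{eq:p}
\langle g\,\tdd,[P]\rangle=p\bigl(-\tq(gu_1,u_2)\bigr)\qquad\text{for all }g\in G.
\end{equation}

To determine $p$, take $g=\exp(-e_x)$. Then $-\tq(gu_1,u_2)=(x\cdot\ell)/\mu$. From $\mathrm{td}(X)|_P=\mathrm{td}(\CT_P)\,\mathrm{td}(\Omega_P)$ we get $\tdd|_P=\exp(-\ci_1(P)/2)\,\mathrm{td}(P)$. So Riemann--Roch on $\BP^n$ gives
\[
\langle g\,\tdd,[P]\rangle=\int_P\exp(x)\,\tdd=\binom{x\cdot\ell+\frac{n-1}{2}}{n},
\]
and consequently
\[
p(t)=\binom{\mu t+\frac{n-1}{2}}{n}.
\]

\emph{Step 3.} The space $\tH$ has signature $(4,b_2(X)-2)$ with $b_2(X)-2\geq2$. So there is a real element $g_0\in G$ with $g_0u_1=u_2$. Then $g_0\tdd$ and $[P]$ are two vectors of square $n+1$ in the positive definite space $J$. By \eqref{eq:p} and the Cauchy--Schwarz inequality,
\[
\binom{\mu+\frac{n-1}{2}}{n}=\langle g_0\tdd,[P]\rangle\leq n+1=\binom{n+1}{n}.
\]
The function $s\mapsto\binom sn$ is strictly increasing for $s\geq n-1$. We conclude that $\mu\leq(n+3)/2$.

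\emph{Step 4.} If $\mu=(n+3)/2$, then Cauchy--Schwarz is an equality and $[P]=g_0\tdd$. For a line bundle $L$, apply \eqref{eq:p} to $g=g_0\exp(-e_L)$. This gives
\[
\chi(X,L)=\langle\exp(-e_L)\tdd,\tdd\rangle=p\bigl(-\tq(\exp(-e_L)u_1,u_1)\bigr)=p\Bigl(1+\frac{q(L)}{4r_X}\Bigr),
\]
which is the asserted formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AVcurves} E.~Amerik and M.~Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015).

\bibitem{AVcone} E.~Amerik and M.~Verbitsky, \emph{Morrison--Kawamata cone conjecture for hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017).

\bibitem{AVorbits} E.~Amerik and M.~Verbitsky, \emph{Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry}, Int. Math. Res. Not. (2020).

\bibitem{AS} U.~Angehrn and Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995).

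\bibitem{Bakker} B.~Bakker, \emph{A classification of Lagrangian planes in holomorphic symplectic varieties}, J. Inst. Math. Jussieu \textbf{16} (2017).

\bibitem{BJ} B.~Bakker and A.~Jorza, \emph{Lagrangian 4-planes in holomorphic symplectic varieties of $\mathrm{K3}^{[4]}$-type}, Cent. Eur. J. Math. \textbf{12} (2014).

\bibitem{BHT} A.~Bayer, B.~Hassett and Y.~Tschinkel, \emph{Mori cones of holomorphic symplectic varieties of K3 type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem{Beckmann} T.~Beckmann, \emph{Atomic objects on hyper-K\"ahler manifolds}, arXiv:2202.01184.

\bibitem{BeckmannExt} T.~Beckmann, \emph{Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure}, Compos. Math. \textbf{159} (2023).

\bibitem{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{35} (2002).

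\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{HHT} D.~Harvey, B.~Hassett and Y.~Tschinkel, \emph{Characterizing projective spaces on deformations of Hilbert schemes of K3 surfaces}, Comm. Pure Appl. Math. \textbf{65} (2012).

\bibitem{HT} B.~Hassett and Y.~Tschinkel, \emph{Intersection numbers of extremal rays on holomorphic symplectic varieties}, Asian J. Math. \textbf{14} (2010).

\bibitem{Huybrechts} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999); erratum, \textbf{152} (2003).

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem{Lazarsfeld} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LL} E.~Looijenga and V.~Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. \textbf{129} (1997).

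\bibitem{MarkmanPrime} E.~Markman, \emph{Prime exceptional divisors on holomorphic symplectic varieties and monodromy reflections}, Kyoto J. Math. \textbf{53} (2013).

\bibitem{MarkmanObs} E.~Markman, \emph{Stable vector bundles on a hyper-K\"ahler manifold with a rank 1 obstruction map are modular}, Kyoto J. Math. \textbf{64} (2024).

\bibitem{MY} E.~Markman and K.~Yoshioka, \emph{A proof of the Kawamata--Morrison cone conjecture for holomorphic symplectic varieties of $\Kn$ or generalized Kummer deformation type}, Int. Math. Res. Not. (2015).

\bibitem{Mongardi} G.~Mongardi, \emph{A note on the K\"ahler and Mori cones of hyperk\"ahler manifolds}, Asian J. Math. \textbf{19} (2015).

\bibitem{MO} G.~Mongardi and C.~Onorati, \emph{Birational geometry of irreducible holomorphic symplectic tenfolds of O'Grady type}, Math. Z. \textbf{300} (2022).

\bibitem{MR} G.~Mongardi and A.~Rapagnetta, \emph{Monodromy and birational geometry of O'Grady's sixfolds}, J. Math. Pures Appl. \textbf{146} (2021).

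\bibitem{Oberdieck} G.~Oberdieck, \emph{Lagrangian planes in hyperk\"ahler varieties of $\Kn$-type}, preprint, 2022.

\bibitem{Song} J.~Song, \emph{Geometry of hyperk\"ahler manifolds}, Ph.D. thesis, Paris, 2022.

\bibitem{Takayama} S.~Takayama, \emph{Local simple connectedness of resolutions of log-terminal singularities}, Internat. J. Math. \textbf{14} (2003).

\bibitem{Verbitsky} M.~Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. \textbf{6} (1996).

\bibitem{Wierzba} J.~Wierzba, \emph{Contractions of symplectic varieties}, J. Algebraic Geom. \textbf{12} (2003).

\bibitem{Yoshioka} K.~Yoshioka, \emph{Bridgeland's stability and the positive cone of the moduli spaces of stable objects on an abelian surface}, Adv. Stud. Pure Math. \textbf{69} (2016).

\end{thebibliography}

\end{document}
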